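\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{mathptmx,amssymb,amsmath,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\zp}{\Z_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cPi}{{}_{\fc}\Pi}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\Gal}{Gal}
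\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\loc}{loc}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{Eisenstein cocycles and tame kernels\\ over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be an imaginary quadratic field. Motivic Eisenstein cocycles give a map from the first homology of a Bianchi space for $F$ to $K_2$ of the ray class field of the same level. We prove that its image contains the entire tame kernel, away from $30$ and from one eigenspace in which a smoothing factor remains. This is the surjectivity half of the analogue over $F$ of Sharifi's conjecture. We also show that the tame kernel of every finite abelian extension of $F$ is generated, away from $6$, by transfers of Steinberg symbols of elliptic units. The main tool is a formula for Kolyvagin derivatives of such symbols.
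\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be an imaginary quadratic field with ring of integers $\cO$. Call a nonzero ideal $\fN$ \emph{rigid} if $\cO^\times$ injects into $(\cO/\fN)^\times$; this excludes only finitely many ideals. For rigid $\fN$, let $F(\fN)$ be the ray class field and let $Y_1(\fN)$ be the Bianchi space, a finite union of hyperbolic $3$-orbifolds. For a prime $p\ge7$, we study a homomorphism
\begin{equation}\label{mainmap}
\Pi_\fN\colon H_1(Y_1(\fN),\zp)\to \varepsilon\bigl(K_2(F(\fN))\otimes\zp\bigr).
\end{equation}
Here $\varepsilon\in\zp[\Gal(F(\fN)/F)]$ is the idempotent that removes the eigenspace of $\omega^2$, where $\omega$ is the mod $p$ cyclotomic character. It equals $1$ unless every prime above $p$ divides $\fN$.

The map \eqref{mainmap} is obtained by removing a smoothing factor from the maps of Lecouturier, Sharifi, Shih and Wang \cite{LSSW}, which are built by the method of Sharifi and Venkatesh \cite{SV}. It factors through the quotient by the Eisenstein ideal $I$ generated by the operators $T_\fl-\Nm\fl-\langle\fl\rangle$ for primes $\fl\nmid\fN$. The question is how much of the tame kernel $K_2(\cO_{F(\fN)})$ is visible, through this map, in the topology of $Y_1(\fN)$.

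We prove the following (see Theorems \ref{surj}, \ref{generate} and \ref{euclid}).

\begin{thm}
For every $F$, every rigid $\fN$ and every $p\ge7$, the image of $\Pi_\fN$ contains $\varepsilon(K_2(\cO_{F(\fN)})\otimes\zp)$. If $\fN$ is not a prime power, then $\Pi_\fN$ induces a surjection
$$
H_1(Y_1(\fN),\zp)/I\,H_1(Y_1(\fN),\zp)\twoheadrightarrow\varepsilon\bigl(K_2(\cO_{F(\fN)})\otimes\zp\bigr).
$$
\end{thm}

\begin{thm}
For every finite abelian extension $K$ of $F$ and every $p\ge5$, the group $K_2(\cO_K)\otimes\zp$ is generated by transfers of Steinberg symbols of elliptic units from ray class fields containing $K$.
\end{thm}

\begin{thm}
If $\cO$ is Euclidean and $p\nmid30\,\Nm\fN$, then every element of $K_2(\cO_{F(\fN)})\otimes\zp$ is a $\zp$-linear combination of Steinberg symbols of elliptic $\fN$-units of $F(\fN)$ itself.
\end{thm}

No hypothesis is made on any class number. In the first two theorems, $p$ may divide the level and the degree, and it may be split, inert or ramified in $F$. We do not prove injectivity on an Eisenstein quotient.

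\subsection{Background on the problem}

Over $\Q$, Busuioc \cite{Bu} and Sharifi \cite{S1} defined a map on the homology of $X_1(N)$ that takes Manin symbols to symbols of cyclotomic units. Sharifi's conjecture, in the form \cite[Conjecture 4.3.5]{SV}, is that it identifies an Eisenstein quotient of homology with the plus part of $K_2(\Z[\mu_N])$, away from $2$. The surjectivity assertion goes back to McCallum and Sharifi \cite{MS}. The results of Fukaya and Kato \cite{FK} on this conjecture rely on a map in the other direction, which comes from the Galois action on the cohomology of modular curves. See \cite{S2} for a recent survey.

Fukaya, Kato and Sharifi \cite[\S4.2]{FKS} asked for a parallel theory over imaginary quadratic fields, a direction also singled out in \cite[\S1.2.3]{SV}. A Bianchi space is not an algebraic variety, so its homology has no comparable Galois action. Goncharov \cite{Go} had related the Bianchi spaces of $\Q(i)$ and $\Q(\mu_3)$ to elliptic units, with rational coefficients. Calegari and Venkatesh \cite[Theorem 4.5.1]{CV} obtained $K_2(\cO)[\frac16]$, the tame kernel of the base field, as a subquotient of Bianchi homology when the first homology at level one is torsion.

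The closest earlier work is \cite{LSSW}. Its authors construct the maps, prove that they are Eisenstein, and prove that they land in the tame kernel when $\fN$ is not a prime power. They leave open whether the maps are nonzero and how they are related to symbols of elliptic units.

\subsection{Our approach}

\subsubsection{Lowering the level}

The cocycle behind $\Pi_\fN$ is determined by a zero-cycle on a product of two CM elliptic curves, and this cycle is preserved by pushforward under isogenies. As a result, the transfer carries the image at any higher level into the image at level $\fN$. We also show that, up to the smoothing factor, a symbol of two elliptic units is a combination of values of the cocycle on products of four elementary matrices. The first theorem is thereby reduced to the second, in which we are free to raise the level.

\subsubsection{Derivatives of symbols}

Suppose that $K$ contains $\mu_p$ and that a prime $\fq$ of $F$ splits completely in $K$. Elliptic units $u,u'$ of $K$ then have companions $v,v'$ of norm $1$ in a cyclic extension $K'/K$ of degree $p$ ramified at $\fq$. If $D$ is Kolyvagin's derivative operator for this extension, we find that
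\begin{equation}\label{introkey}
\Nm_{K'/K}\{Dv,v'\}=\sum_{\lambda\mid\fq}\log_\lambda(u)\log_\lambda(u')\,[\zeta,\lambda]\quad\text{in }K_2(\cO_K)/p.
\end{equation}
Here $\log_\lambda$ is a discrete logarithm, and $[\zeta,\lambda]$ is the element that Tate's exact sequence attaches to the ideal class of $\lambda$. As $\fq$ varies, we reach the part of the tame kernel that comes from the class group, provided that $u$ and $u'$ are not $p$th powers.

That proviso is a condition of Vandiver type, and we cannot assume it. We instead differentiate in several more directions, which replaces $u$ and $u'$ by Kolyvagin classes. Rubin's index formula allows us to make these indivisible by $p$. The rest of the tame kernel is detected by Hilbert symbols at $p$, and we treat it using the same classes and global reciprocity.

\subsubsection{Relationship to other work}

Level compatibility over $\Q$ was derived from the cocycle of \cite{SV} by Lecouturier and Wang \cite{LW}, and Proposition \ref{level} is a counterpart of their result. The arguments of \S\ref{classes} are adapted from Kolyvagin \cite{Ko} and Rubin \cite{R1}, and Proposition \ref{recip} reflects the theory of core vertices of Mazur and Rubin \cite{MR}. Reading derivative classes as leading terms in a group ring is an idea found in the work of Darmon \cite{Da}, and splitting conditions among the auxiliary primes were used by Kurihara \cite{Ku}. These tools normally serve to bound Selmer groups. We apply them to two Euler systems at once in order to produce generators.

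\subsection{An outline}

Section \ref{prelim} collects facts on tame kernels and elliptic units and proves the identity behind \eqref{introkey}. Section \ref{geom} constructs $\Pi_\fN$ and places transfers of symbols in its image. Sections \ref{deriv} and \ref{gens}, which are independent of Section \ref{geom}, prove that these transfers generate. Section \ref{image} combines the two parts and gives applications.

\section{Preliminaries on tame kernels and elliptic units}\label{prelim}

We discuss $K_2$ of number rings in \S\ref{tame} and complex multiplication in \S\ref{ell}. Throughout, $p\ge5$ is prime and $K_2(R)_p=K_2(R)\otimes\zp$. The Artin symbol of an ideal $\fb$ of $\cO$ is denoted $\sigma_\fb$.

\subsection{Tame kernels}\label{tame}

Let $K$ be a number field. The tame symbol at a prime $\lambda$, with valuation $v_\lambda$ and residue field $\F_\lambda$, sends $\{f,g\}$ to $(-1)^{v_\lambda(f)v_\lambda(g)}g^{v_\lambda(f)}f^{-v_\lambda(g)}$. The tame symbols give an exact sequence, compatible with transfers,
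$$
0\to K_2(\cO_K)_p\to K_2(K)_p\to\bigoplus_{\lambda\nmid p}\F_\lambda^\times\otimes\zp\to0.
$$
For $\lambda\nmid p$ and $\zeta\in\mu_p(\F_\lambda)$, choose $\beta\in K_2(K)_p$ with tame symbol $\zeta$ at $\lambda$ and trivial tame symbols elsewhere. Let $[\zeta,\lambda]\in K_2(\cO_K)/p$ be the class of $p\beta$, which does not depend on $\beta$. The following is \cite[Theorem 6.2]{Ta}, with the first map described as in \cite[\S3]{Ke}.

\begin{theorem}[Tate]\label{tate}
If $\mu_p\subset K$, there is an exact sequence
$$
0\to\mu_p\otimes\Cl(\cO_K[\tfrac1p])\xrightarrow{\iota}K_2(\cO_K)/p\to\bigoplus_{w\mid p}\mu_p\to\mu_p\to0,
$$
in which $\iota(\zeta\otimes\lambda)=[\zeta,\lambda]$, the next map is given by Hilbert symbols, and the last is the product.
\end{theorem}

We shall also use a standard consequence of Tate's work.

\begin{lemma}\label{normonto}
For a finite Galois extension $K'/K$, the transfer $K_2(\cO_{K'})_p\to K_2(\cO_K)_p$ is surjective.
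\end{lemma}

\begin{proof}
Let $S$ consist of the ramified primes and the primes above $p$. By \cite{Ta}, we have $K_2(\cO_{K',S})_p\cong H^2(\cO_{K',S},\zp(2))$. As the $p$-cohomological dimension is at most $2$, the transfer identifies the $\Gal(K'/K)$-coinvariants of this group with $K_2(\cO_{K,S})_p$. The norm likewise identifies the coinvariants of $\bigoplus_{\mu\mid\lambda}\F_\mu^\times$ with $\F_\lambda^\times$. Now take coinvariants in the exact sequence
$K_2(\cO_{K'})_p\to K_2(\cO_{K',S})_p\to\bigoplus_{\mu\mid S}\F_\mu^\times\otimes\zp\to0$.
\end{proof}

Let $K'/K$ be cyclic of degree $p$ and unramified above $p$. Choose a generator $\tau$ of its Galois group and set $D=\sum_{i=1}^{p-1}i\tau^i$, so that $(\tau-1)D=p-\Nm$, where $\Nm=\Nm_{K'/K}$. For a ramified prime $\lambda$, let $\zeta_\lambda\in\F_\lambda^\times$ be the reduction of $\tau\pi/\pi$ for a uniformizer $\pi$ above $\lambda$. It has order $p$. A unit $v$ of $K'$ of norm $1$ reduces to $\zeta_\lambda^{i_\lambda(v)}$ for a unique $i_\lambda(v)\in\F_p$.

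\begin{proposition}\label{key}
For $v,v'\in\cO_{K'}^\times$ of norm $1$, we have
$$
\Nm\{Dv,v'\}=\sum_{\lambda\ \mathrm{ramified}}i_\lambda(v)\,i_\lambda(v')\,[\zeta_\lambda,\lambda]\quad\text{in }K_2(\cO_K)/p.
$$
\end{proposition}

\begin{proof}
Write $v=\tau y/y$ by Hilbert's Theorem 90, and set $\beta=\Nm\{y,v'\}$. Then $Dv=y^p/\Nm y$, so the projection formula gives
$$
\Nm\{Dv,v'\}=p\beta-\{\Nm y,\Nm v'\}=p\beta.
$$
Since $v$ is a unit, $y$ has the same valuation $n_\lambda$ at all primes above a given $\lambda$. If $\lambda$ is unramified, the tame symbol of $\beta$ at $\lambda$ is therefore the reduction of $(\Nm v')^{n_\lambda}=1$. If $\lambda$ is ramified, it is $\zeta_\lambda^{i_\lambda(v')n_\lambda}$, and $v=\tau y/y$ shows that $n_\lambda\equiv i_\lambda(v)\bmod p$.
\end{proof}

\subsection{Elliptic units}\label{ell}

We recall the following from \cite[\S\S1.3, 15.3--15.5]{Ka} and \cite[Chapter II]{dS}. We say that a torsion element of an $\cO$-module has \emph{level} $\fM$ if its annihilator is $\fM$.

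For rigid $\fM$, there is an elliptic curve $E$ over $F(\fM)$ with normalized complex multiplication by $\cO$ and a rational point $t$ of level $\fM$. For $\fM\mid\fM'$, the points of $E[\fM']$ generate $F(\fM')$. Their Galois action identifies $\Gal(F(\fM')/F(\fM))$ with the kernel of $(\cO/\fM')^\times\to(\cO/\fM)^\times$. For $\fb$ prime to $\fM$, there is a unique isomorphism over $F(\fM)$
\begin{equation}\label{CM}
(E,t)^{\sigma_\fb}\cong(E/E[\fb],\ t\bmod E[\fb]).
\end{equation}

For $\fc$ prime to $6$, let ${}_\fc\theta$ be Kato's theta function on $E$. It has divisor $\Nm\fc\,(0)-E[\fc]$ and is compatible with norms along isogenies whose kernel is prime to $\fc$. Given an integer $a>1$ prime to $6\fM$, let $C(\fM)\subset\cO_{F(\fM)}^\times$ be the group generated by the conjugates over $F$ of the units
$$
{}_a\theta(s)/{}_a\theta(s'),\qquad s,s'\in E\text{ of level }\fM.
$$
By \eqref{CM}, each conjugate is a ratio of the same kind on a curve $\fb^{-1}\otimes_\cO E$.

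Suppose that $\fM$ is not a prime power. Choose a generator $t_\fq$ of $E[\fq]$ for each prime $\fq\nmid a\fM$. For squarefree $\fm$ prime to $a\fM$, the element $z_\fm={}_a\theta(t+\sum_{\fq\mid\fm}t_\fq)$ is a unit of $F(\fM\fm)$. For $\fq\nmid a\fM\fm$, we have
\begin{equation}\label{ES}
\Nm_{F(\fM\fm\fq)/F(\fM\fm)}\,z_{\fm\fq}=z_\fm^{\sigma_\fq-1},\qquad z_{\fm\fq}\equiv z_\fm\ \text{ modulo each prime above }\fq.
\end{equation}

Let $L_0\subset F(\fM)$ be an extension of $F$ whose Galois group $\Delta$ has order prime to $p$. Let $k$ be a finite field of characteristic $p$ containing the values of all characters of $\Delta$, and let $W$ be its ring of Witt vectors. We identify characters with their Teichm\"uller lifts and write $X^\chi$ for the $\chi$-eigenspace of $X\otimes W$. Call $\chi$ \emph{generic} if
\begin{itemize}
\item $\chi$ is ramified at some prime, and $\chi(\sigma_{a\cO})\not\equiv a^2\bmod p$;
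\item $\chi$ differs from both $1$ and $\omega$ on the decomposition group of each prime dividing $\fM$.
\end{itemize}

\begin{theorem}[Rubin]\label{gras}
Let $\chi$ be generic, and let $d$ be the $W$-length of $\Cl(L_0)^\chi$. Then the $\chi$-component of $\Nm_{F(\fM)/L_0}z_1$ is $p^d$ times a generator of the free rank one $W$-module $(\cO_{L_0}^\times)^\chi$.
\end{theorem}

This is a case of the Gras conjecture for $F$: for $p\nmid6|\Delta|$ and $\chi\ne1$, the $\chi$-parts of the class group and of the units modulo elliptic units have the same length. See \cite[Theorem 3.3]{R1}, and \cite{R2} and \cite{OV} for fields that need not contain the Hilbert class field. Our element generates the $\chi$-part of the elliptic units by the distribution relations, because genericity makes the smoothing factor at $a$ and the Euler factors at $\fM$ into units of $W$.

\section{Products of CM elliptic curves}\label{geom}

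In this section $p\ge7$. In \S\ref{bracket} and \S\ref{maps}, we give the construction of \cite{SV,LSSW} in a form adapted to isogenies. In \S\ref{change} we compare different levels, and in \S\ref{symbols} we evaluate on products of elementary matrices.

\subsection{The specialized cocycles}\label{bracket}

Let $A$ be a product of two elliptic curves over a number field $K$. Let $\sK_2\to\sK_1\to\sK_0$ be the Gersten complex
$$
K_2(K(A))\xrightarrow{\partial}\bigoplus_{\text{curves }C}K(C)^\times\xrightarrow{\partial}\bigoplus_{\text{closed points}}\Z,
$$
tensored with $\Z[\frac1{30}]$. Let $\sK^{(0)}$ be the subcomplex of elements fixed by the trace $[\ell]_*$ for almost all primes $\ell$. Then
\begin{equation}\label{exact}
0\to\sK_2^{(0)}\to\sK_1^{(0)}\to\sK_0^{(0)}
\end{equation}
is exact. This is \cite[Lemma 6.2.1]{SV}. It is stated there for the square of a curve, but the proof uses only \cite[Proposition 6.1.2]{SV}, which applies to any abelian surface. Pullback and pushforward by isogenies preserve $\sK^{(0)}$, and exterior products of trace-fixed elements are trace-fixed \cite[Example 2.3.2]{SV}.

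Let $Z\in\sK_0^{(0)}$ and $x\in A(K)$. A \emph{lift of $Z$ avoiding $x$} is an element $\eta\in\sK_1^{(0)}$ with $\partial\eta=Z$ that is supported on curves not containing $x$. Suppose that such a lift exists, and let $\gamma$ be an automorphism of $A$ fixing $Z$ and $x$. By \eqref{exact}, there is a unique $\Theta_\gamma\in\sK_2^{(0)}$ with $\partial\Theta_\gamma=(\gamma^*-1)\eta$. It has no residue along any curve through $x$, so it can be specialized there \cite[Remark 2.2.3]{SV}. We set
$$
\langle Z,x,\gamma\rangle=x^*\Theta_\gamma\in K_2(K)_p.
$$

\begin{lemma}\label{formal}
The element $\langle Z,x,\gamma\rangle$ is independent of $\eta$. It is additive in $Z$, a homomorphism in $\gamma$, and compatible with embeddings of $K$. Moreover, let $f\colon A\to A'$ be an isogeny, and let $\gamma'$ be an automorphism of $A'$ with $f\gamma=\gamma'f$.
\begin{enumerate}
\item[a.] We have $\langle f^*Z',x,\gamma\rangle=\langle Z',f(x),\gamma'\rangle$ if $\gamma x=x$ and the right side is defined.
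\item[b.] Let $x'\in A'(K)$. If $\gamma$ fixes $Z$ and each geometric point of $f^{-1}(x')$, and $Z$ has a lift avoiding this fiber, then
$$
\langle f_*Z,x',\gamma'\rangle=\sum_{y}\Nm_{K(y)/K}\langle Z,y,\gamma\rangle,
$$
where $y$ runs over the closed points of the fiber.
\item[c.] We have $\langle\sum_{i=0}^{e-1}(\gamma^i)^*Z,x,\gamma\rangle=\langle Z,x,\gamma^e\rangle$ if $\gamma x=x$ and the right side is defined.
\end{enumerate}
\end{lemma}

\begin{proof}
Two lifts differ by $\partial\psi$ for some $\psi\in\sK_2^{(0)}$ that is regular at $x$, and $x^*(\gamma^*-1)\psi=0$. By uniqueness, $\Theta_{\gamma_1\gamma_2}=\gamma_2^*\Theta_{\gamma_1}+\Theta_{\gamma_2}$. The first assertions follow. For (a), (b) and (c), use the lifts $f^*\eta'$, $f_*\eta$ and $\sum_i(\gamma^i)^*\eta$. The resulting elements of $\sK_2^{(0)}$ are $f^*\Theta_{\gamma'}$, $f_*\Theta_\gamma$ and $\Theta_{\gamma^e}$. In (b), we also use that transfer along a finite \'etale map commutes with base change.
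\end{proof}

\subsection{Maps on the homology of $Y_1(\fN)$}\label{maps}

Fix a rigid $\fN$ and a curve $E$ over $F(\fN)$ as in \S\ref{ell}. We consider the surfaces $A=\Lambda\otimes_\cO E$, where $\Lambda$ is a projective $\cO$-module of rank $2$. This class is closed under quotients by finite $\cO$-submodules, and the group of $\cO$-linear automorphisms of $A$ is $\GL(\Lambda)$.

Let $\fN\mid\fM$. The group $\SL(\Lambda)$ is transitive on the points of $A$ of level $\fM$, all of which are defined over $F(\fM)$. The space $Y_1(\fM)$ has one component for each isomorphism class of pairs $(A,x)$ with $x$ of level $\fM$. That component is the quotient of hyperbolic $3$-space by the stabilizer $\Gamma_x$ of $x$ in $\GL(\Lambda)$. Since $\Gamma_x$ has no $p$-torsion,
$$
H_1(Y_1(\fM),\zp)=\bigoplus_{(A,x)}\Gamma_x^{\mathrm{ab}}\otimes\zp.
$$
We write $[x,\gamma]$ for the class of $\gamma\in\Gamma_x$. Let $\pi_\fb\colon A\to A/A[\fb]$ be the quotient map. For $\fb$ prime to $\fM$, it induces the diamond operator $\langle\fb\rangle$. For a prime $\fl\nmid\fM$, the operator $T_\fl$ comes from the correspondence $(A,x)\mapsto\sum_C(A/C,x\bmod C)$, where $C$ runs over the $\cO/\fl$-lines in $A[\fl]$.

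For $\fc$ prime to $6p\fM$, set
$$
Z_\fc=\Nm\fc^2\,(0)-A[\fc]=(\Nm\fc^2-\pi_\fc^*)(0).
$$
Given $x$ of level $\fM$, transitivity lets us write $A=E_1\times E_2$ in such a way that both coordinates of $x$ have level $\fM$. Then
\begin{equation}\label{lift}
\eta=\Nm\fc\cdot{}_\fc\theta\boxtimes(0)+E_1[\fc]\boxtimes{}_\fc\theta
\end{equation}
is a lift of $Z_\fc$ avoiding every nonzero point of $\cO x$. We may thus define
$$
\cPi_\fM\colon H_1(Y_1(\fM),\zp)\to K_2(F(\fM))_p,\qquad[x,\gamma]\mapsto\langle Z_\fc,x,\gamma\rangle.
$$
This is the map of \cite{LSSW}, written without coordinates. The next proposition is essentially due to its authors, and we include the short proof in our conventions.

\begin{proposition}\label{hecke}
For $\fb$ and $\fl$ prime to $\fM$, and $\fc,\fd$ prime to $6p\fM$, we have
$$
\cPi_\fM\circ\langle\fb\rangle=\sigma_\fb\circ\cPi_\fM,\qquad\cPi_\fM\circ T_\fl=(\Nm\fl+\sigma_\fl)\circ\cPi_\fM,
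$$
and $(\Nm\fd^2-\sigma_\fd)\,\cPi_\fM=(\Nm\fc^2-\sigma_\fc)\,{}_\fd\Pi_\fM$.
\end{proposition}

\begin{proof}
The first identity follows from \eqref{CM} upon tensoring with $\Lambda$. Let $f_C\colon A\to A/C$ be the quotient maps in the definition of $T_\fl$. Applying Lemma \ref{formal}(a) and (c) to each orbit of $\gamma$ on the lines $C$ gives $\cPi_\fM(T_\fl[x,\gamma])=\langle\sum_Cf_C^*Z_\fc,x,\gamma\rangle$. Since $\sum_CC=\Nm\fl\,(0)+A[\fl]$ as cycles, we have $\sum_Cf_C^*Z_\fc=(\Nm\fl+\pi_\fl^*)Z_\fc$. This proves the second identity. The third holds because $(\Nm\fd^2-\pi_\fd^*)Z_\fc$ is symmetric in $\fc$ and $\fd$.
\end{proof}

A maximal ideal of $\zp[\Gal(F(\fM)/F)]$ contains all the elements $\Nm\fc^2-\sigma_\fc$ only if its residual character is $\omega^2$. Let $\varepsilon$ be the idempotent that removes this local factor, with $\varepsilon=1$ if $\omega^2$ does not factor through $\Gal(F(\fM)/F)$. Note that $\omega^2$ is ramified at each prime above $p$, as $p\ge7$. Write $\varepsilon=\sum_ir_i(\Nm\fc_i^2-\sigma_{\fc_i})$, and set $\Pi_\fM=\varepsilon\sum_ir_i\cdot{}_{\fc_i}\Pi_\fM$. By Proposition \ref{hecke}, this is the unique map to $\varepsilon K_2(F(\fM))_p$ with
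\begin{equation}\label{unsmooth}
(\Nm\fc^2-\sigma_\fc)\,\Pi_\fM=\varepsilon\cdot\cPi_\fM\quad\text{for all }\fc.
\end{equation}

\subsection{Change of level}\label{change}

\begin{proposition}\label{level}
Let $\fN\mid\fM$, let $\fq$ be a prime, and let $\fc$ be prime to $6p\fM\fq$. There is a homomorphism $\beta\colon H_1(Y_1(\fM\fq),\zp)\to H_1(Y_1(\fM),\zp)$, independent of $\fc$, such that
$$
\Nm_{F(\fM\fq)/F(\fM)}\circ\cPi_{\fM\fq}=\cPi_\fM\circ\beta.
$$
\end{proposition}

\begin{proof}
Let $x\in A$ have level $\fM\fq$, and let $f$ be the quotient map by $\fM x\cong\cO/\fq$. Then $f(x)$ has level $\fM$, and $f_*Z_\fc=Z_\fc$. Any $\gamma\in\Gamma_x$ fixes $\cO x$ pointwise, so it induces an automorphism $\gamma'$ of the quotient.

The fiber of $f$ through $x$ is $(1+\fM)x$, and the lift \eqref{lift} avoids it. Its points of level $\fM\fq$ form a single closed point over $F(\fM)$, with residue field $F(\fM\fq)$. If $\fq\mid\fM$, there are no other points. Otherwise there is exactly one more, a point $x_0$ of level $\fM$. By Lemma \ref{formal}(b), we may take
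$$
\beta[x,\gamma]=[f(x),\gamma']-[x_0,\gamma],
$$
with the last term omitted if $\fq\mid\fM$.
\end{proof}

\subsection{Symbols}\label{symbols}

Let $A=E_1\times E_2$ with $E_i=\fb_i\otimes_\cO E$, and let $a>1$ be prime to $6\fM$. For $\alpha\in\Hom(E_2,E_1)$ and $\alpha'\in\Hom(E_1,E_2)$, we have the \emph{upper} and \emph{lower} elementary automorphisms
$$
n(\alpha)(z_1,z_2)=(z_1+\alpha z_2,z_2),\qquad\bar n(\alpha')(z_1,z_2)=(z_1,z_2+\alpha'z_1).
$$
Let $x$ have level $\fM$. A \emph{loop} at $x$ is a product $\gamma=g_r\cdots g_1\in\Gamma_x$ of elementary automorphisms such that each point $x_m=g_m\cdots g_1x$, for $0\le m\le r$, has two nonzero coordinates. Let $\xi=\{{}_a\theta(z_1),{}_a\theta(z_2)\}\in\sK_2^{(0)}$, and let $d_{ij}=\mathrm{diag}(a^i,a^j)$.

\begin{proposition}\label{loop}
For a loop in which all the entries $\alpha,\alpha'$ are divisible by $a$, we have
$$
\sum_{i,j\in\{0,1\}}(-a^2)^{2-i-j}\,\cPi_\fM[d_{ij}x,\,d_{ij}\gamma d_{ij}^{-1}]=(\Nm\fc^2-\sigma_\fc)\sum_{g_m\ \mathrm{lower}}\bigl(x_{m-1}^*\xi-x_m^*\xi\bigr).
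$$
\end{proposition}

\begin{proof}
The hypothesis ensures that each $d_{ij}\gamma d_{ij}^{-1}$ is an automorphism. Set $\delta_i=a^2(0)-E_i[a]$ and $\delta=\delta_1\boxtimes\delta_2$. Then
$$
\sum_{i,j}(-a^2)^{2-i-j}d_{ij}^*Z_\fc=(\Nm\fc^2-\pi_\fc^*)\delta,
$$
where the cycle being pulled back is the analogue of $\delta$ on $A/A[\fc]$. The elements $\eta_1={}_a\theta\boxtimes\delta_2$ and $\eta_2=\delta_1\boxtimes{}_a\theta$ are lifts of $\delta$ avoiding every $x_m$. By Lemma \ref{formal}(a) and \eqref{CM}, the left side of the desired formula is therefore $(\Nm\fc^2-\sigma_\fc)\langle\delta,x,\gamma\rangle$.

We compute $\langle\delta,x,\gamma\rangle$ using $\eta_1$. An upper $g_m$ is the identity on $E_1\times E_2[a]$, so it fixes $\eta_1$. Similarly, a lower $g_m$ fixes $\eta_2$. Since $\partial\xi=\eta_2-\eta_1$, a lower $g_m$ satisfies $(g_m^*-1)\eta_1=\partial(\xi-g_m^*\xi)$. It remains to substitute these into $\gamma^*-1=\sum_m(g_{m-1}\cdots g_1)^*(g_m^*-1)$ and specialize at $x$.
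\end{proof}

\begin{corollary}\label{inimage}
Let $\fN\mid\fM$, with $\fM$ prime to $a\fc$. For $u,u'\in C(\fM)$, the element
$(\Nm\fc^2-\sigma_\fc)\,\Nm_{F(\fM)/F(\fN)}\{u,u'\}$ lies in the image of $\cPi_\fN$.
\end{corollary}

\begin{proof}
By bilinearity, we may take $u={}_a\theta(s_1)/{}_a\theta(s_1')$ and $u'={}_a\theta(s_2)/{}_a\theta(s_2')$, with $s_i,s_i'\in E_i$ of level $\fM$. Each of these points generates $E_i[\fM]$, and $a\Hom(E_i,E_j)$ surjects onto $\Hom_\cO(E_i[\fM],E_j[\fM])$. So there is a loop
$$
(s_1,s_2)\mapsto(s_1',s_2)\mapsto(s_1',s_2')\mapsto(s_1,s_2')\mapsto(s_1,s_2)
$$
with entries divisible by $a$. For this loop, the sum on the right in Proposition \ref{loop} is $-\{u,u'\}$. Now apply Proposition \ref{level} repeatedly.
\end{proof}

\section{Derivatives of elliptic units}\label{deriv}

We return to $p\ge5$. In \S\ref{aux} we choose auxiliary primes. In \S\ref{classes} we construct derivative classes that are indivisible by $p$, and in \S\ref{leading} we identify them with leading terms in a group ring.

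Let $\fM$ be a rigid multiple of $p$ that is not a prime power. Set $L=F(\fM)$, and write $\Gal(L/F)=\Delta\times P$ with $P$ the Sylow $p$-subgroup. Set $L_0=L^P$, which contains $\mu_p$. We fix an identification $\mu_p\cong\F_p$ and write multiplicative groups additively after tensoring with $W$ or $k$.

Fix generic characters $\chi$ and $\chi'$ of $\Delta$. Objects attached to $\chi'$ carry a prime, and statements made for $\chi$ hold equally for $\chi'$. Fix $M=p^e$, with $e$ greater than twice the length of each of $\Cl(L_0)^\chi$ and $\Cl(L_0)^{\chi'}$. All auxiliary primes are taken prime to $a\fM$ and to a fixed ideal $\fc$.

\subsection{Auxiliary primes}\label{aux}

An \emph{admissible} ideal is a squarefree product $\fn$ of primes that split completely in $L$, together with the following data for each $\fl\mid\fn$: a cyclic extension $F^\fl/F$ of degree $M$, with a generator $\tau_\fl$ of its Galois group, which is totally ramified at $\fl$, unramified elsewhere, and completely split at the primes dividing $p\fn/\fl$. Let $F^\fn$ be the compositum of these fields and $G_\fn$ its Galois group. Then $\Gal(LF^\fn/F)=\Delta\times P\times G_\fn$.

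Let $\Omega_\fn$ be the finite extension of $L_0(\mu_M)$ generated by the $M$th roots of all $\alpha\in F^\times$ whose valuations outside $p\fn$ are divisible by $M$. Set $\Omega_\fn^+=\Omega_\fn LF^\fn$. A prime $\fq\nmid\fn$ is \emph{auxiliary} for $\fn$ if it splits completely in $\Omega_\fn$. The following is a form of the criterion of Gras and Munnier \cite{GM}.

\begin{lemma}
If $\fq$ is auxiliary for $\fn$, there is a cyclic extension $F^\fq/F$ of degree $M$ that is totally ramified at $\fq$, unramified elsewhere, and completely split at the primes dividing $p\fn$.
\end{lemma}

\begin{proof}
Let $J$ be the id\`ele group of $F$, and let $U$ be the open subgroup of id\`eles that are units outside $p\fn\infty$. Compose the projection $U\to(\cO/\fq)^\times$ with a surjection onto $\Z/M\Z$. The hypothesis on $\fq$ shows that this character is trivial on $U\cap F^\times J^M$. It therefore extends to the $\Z/M\Z$-module $J/F^\times J^M$, and we apply class field theory.
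\end{proof}

We choose such a field and a generator $\tau_\fq$, and we define $F^{\fn\fq}$ and $G_{\fn\fq}$ accordingly. If $\fq$ splits completely in $\Omega_\fn^+$, then $\fn\fq$ is again admissible.

Write $G_K$ for the absolute Galois group of a field $K$. A continuous homomorphism $h\colon G_{L_0}\to k$ has \emph{type} $\rho$ if $h(gsg^{-1})=\rho(g)h(s)$ for $g\in G_F$. For example, the Kummer character $f_y$ of $y\in(L_0^\times/p)^\chi$ has type $\omega\chi^{-1}$, and a linear functional on $\Cl(L_0)^\chi$ gives a homomorphism of type $\chi$. Neither type is $1$ or $\omega$.

\begin{lemma}\label{cheb}
Let $h\ne0$ have type $\rho$.
\begin{enumerate}
\item[a.] If $\rho\notin\{1,\omega\}$, then $h$ is nonzero on $G_{\Omega_\fn^+}$.
\item[b.] If $\rho=1$ and $h$ is unramified above $p$, then $h$ is nonzero on $G_{\Omega_\fn}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $G_F$ acts through the cyclotomic character on $\Gal(\Omega_\fn^+/LF^\fn(\mu_M))$ and trivially on $\Gal(LF^\fn(\mu_M)/L_0)$. This gives (a). As $\omega\ne1$, the same reasoning shows that a counterexample to (b) would factor through $\Gal(L_0(\mu_M)/L_0)$. That extension is totally ramified above $p$, because the ramification indices of $L_0/\Q$ are prime to $p$.
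\end{proof}

A group is not the union of four subgroups of index at least $5$. So, given at most four nonzero homomorphisms $G_K\to k$, with $K/F$ finite Galois, the Chebotarev theorem provides infinitely many primes of $F$ that split completely in $K$ and have a Frobenius on which all of them are nonzero. We use this repeatedly in combination with Lemma \ref{cheb}.

\subsection{The derivative classes}\label{classes}

Let $\fm$ divide $\fn\fq$, where $\fn$ is admissible and $\fq$ is auxiliary for $\fn$. Let $\tilde u_\fm$ and $u_\fm$ be the $\chi$-components of the norms of $z_\fm$ to $LF^\fm$ and $L_0F^\fm$, respectively. For $\fl\mid\fm$, set $\Nm_\fl=\sum_{i=0}^{M-1}\tau_\fl^i$ and $D_\fl=\sum_{i=0}^{M-1}i\tau_\fl^i$. By \eqref{ES}, we have
\begin{equation}\label{ES2}
\Nm_\fl\tilde u_\fm=(\sigma_\fl-1)\tilde u_{\fm/\fl},\qquad\tilde u_\fm\equiv\tfrac{\Nm\fl-1}{M}\,\tilde u_{\fm/\fl}\ \text{ above }\fl,
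\end{equation}
and likewise for $u_\fm$.

The module $X_\fm=((L_0F^\fm)^\times)^\chi$ is torsion-free since $\chi\ne\omega$. Hilbert's Theorem 90 then gives $(X_\fm/M)^{G_\fm}=X_1/M$. Set $D_\fm=\prod_{\fl\mid\fm}D_\fl$. The identity $(\tau_\fl-1)D_\fl=M-\Nm_\fl$ and induction on $\fm$ show that $D_\fm u_\fm$ is $G_\fm$-fixed modulo $M$. It thus defines a class $\kappa_\fm\in X_1/M$.

Let $\zeta\in(\cO/\fq)^\times$ be the reduction of $\tau_\fq\pi/\pi$, for $\pi$ a uniformizer of $F^\fq$ above $\fq$. It has order $M$. For a prime $\lambda\mid\fq$ of $L_0$ and a unit $y$ at $\lambda$, define $\log_\lambda y\in\Z/M\Z$ by
\begin{equation}\label{log}
y^{(\Nm\fq-1)/M}\equiv\zeta^{\log_\lambda y}\bmod\lambda,
\end{equation}
and extend $W$-linearly. Modulo $p$, it is $f_y(\Fr_\lambda)$ times an element of $\F_p^\times$ independent of $y$. For $\lambda\mid\fl\mid\fn$, let $\mathcal{N}_\lambda\subset L_{0,\lambda}^\times\otimes k$ be the span of the local norms from $F^\fl$. It is a line spanned by a uniformizer.

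\begin{lemma}\label{local}
Let $\fm$ be $\fn$ or $\fn\fq$, and let $\lambda$ be a prime of $L_0$.
\begin{enumerate}
\item[a.] If $\lambda\nmid\fm$, then $v_\lambda(\kappa_\fm)=0$ in $W/M$.
\item[b.] If $\lambda\mid\fq$, then $v_\lambda(\kappa_{\fn\fq})=-\log_\lambda\kappa_\fn$ in $W/M$.
\item[c.] If $\lambda\mid\fn$, then the image of $\kappa_\fm$ in $L_{0,\lambda}^\times\otimes k$ lies in $\mathcal{N}_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose representatives with $D_\fm u_\fm=\kappa_\fm+M\beta_\fm$, where $\kappa_\fm\in X_1$ and $\beta_\fm\in X_\fm$. Taking valuations gives (a).

For (b), part (a) and weak approximation allow us to suppose that $\kappa_\fn$, and hence $\beta_\fn$, has valuation zero above $\fq$. Apply $\tau_\fq-1$ to the equation for $\fm=\fn\fq$ and cancel $M$. This gives
$$
(\tau_\fq-1)\beta_{\fn\fq}=D_\fn u_{\fn\fq}-(\sigma_\fq-1)\beta_\fn.
$$
Reduce at a prime $\mu\mid\lambda$ of $L_0F^{\fn\fq}$. As $v_\mu(\beta_{\fn\fq})=-v_\lambda(\kappa_{\fn\fq})$, the left side becomes $-v_\lambda(\kappa_{\fn\fq})\,\zeta$. By \eqref{ES2}, the right side becomes
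$$
\tfrac{\Nm\fq-1}{M}(\kappa_\fn+M\beta_\fn)-(\Nm\fq-1)\beta_\fn=\tfrac{\Nm\fq-1}{M}\,\kappa_\fn.
$$

For (c), the prime $\fl$ below $\lambda$ splits completely in $L_0F^{\fm/\fl}$, so $\Nm_\fl u_\fm=0$. Write $D_{\fm/\fl}u_\fm=(\tau_\fl-1)y$. Then $D_\fm u_\fm=My-\Nm_\fl y$, so $\kappa_\fm=-\Nm_\fl y$ in the submodule $X_{\fm/\fl}/M$ of $X_\fm/M$. Now localize above $\lambda$.
\end{proof}

Call an admissible $\fn$ \emph{primitive} if $\fn\ne\cO$ and both $\kappa_\fn$ and $\kappa'_\fn$ are nonzero modulo $p$.

\begin{proposition}\label{primitive}
There is a primitive admissible ideal.
\end{proposition}

\begin{proof}
Let $d_\fn$ be the length of $\Cl_\fn=\Cl(\cO_{L_0}[1/\fn])^\chi$, and let $j_\fn\le e$ be maximal with $\kappa_\fn\in p^{j_\fn}X_1/M$. Theorem \ref{gras} says that $j_1=d_1$. Suppose that $j_\fn\le d_\fn$ and $j_\fn'\le d_\fn'$. We shall find an admissible $\fn\fq$ satisfying the same inequalities, for which each of $d_\fn$ and $d_\fn'$ drops unless it is already zero. The proposition follows by iteration.

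Write $\kappa_\fn=p^{j_\fn}y$ with $y\notin pX_1$. Choose $\fq$ split completely in $\Omega_\fn^+$, and $\lambda\mid\fq$, such that $\log_\lambda y$ is a unit and, if $\Cl_\fn\ne0$, the image $[\lambda]$ of $\lambda$ in $\Cl_\fn$ is nonzero. Impose the same conditions for $\chi'$. These are at most four conditions of the kind allowed by Lemma \ref{cheb}(a).

By Lemma \ref{local}(b), $v_\lambda(\kappa_{\fn\fq})$ is $p^{j_\fn}$ times a unit, so $j_{\fn\fq}\le j_\fn$. Write $\kappa_{\fn\fq}=p^{j_{\fn\fq}}y_1$. The valuations of $y_1$ outside $\fn\fq$ are divisible by $p^{e-j_{\fn\fq}}$, which kills $\Cl_\fn$. The divisor of $y_1$ thus shows that $p^{j_\fn-j_{\fn\fq}}[\lambda]=0$. Since $\Cl_{\fn\fq}=\Cl_\fn/W[\lambda]$, we get $d_\fn-d_{\fn\fq}\le j_\fn-j_{\fn\fq}$, and so $j_{\fn\fq}\le d_{\fn\fq}$.
\end{proof}

From now on, the classes $\kappa_\fm$ are taken modulo $p$. For a prime $\fp\mid p$ of $F$, let $V_\fp$ be the $\chi$-part of $\bigoplus_{w\mid\fp}L_{0,w}^\times\otimes k$, and set $V=\bigoplus_{\fp\mid p}V_\fp$. By genericity and the local Euler characteristic formula, $\dim V_\fp=[F_\fp:\Q_p]$.

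\begin{proposition}\label{recip}
Let $\fn$ be primitive, and let $b\colon V\to k$ be linear with $b(\kappa_\fn)=0$. There is a homomorphism $h$ of type $\chi$, zero if and only if $b$ is zero, such that
\begin{equation}\label{recipeq}
b(\kappa_{\fn\fq})=|\Delta|\,h(\Fr_\lambda)\log_\lambda\kappa_\fn
\end{equation}
for every $\fq$ auxiliary for $\fn$ and every $\lambda\mid\fq$.
\end{proposition}

\begin{proof}
Let $J$ be the $\chi$-part of the id\`ele group of $L_0$ tensored with $k$. Let $U\subset J$ consist of the elements that are arbitrary above $p$, lie in $\mathcal{N}_\lambda$ for $\lambda\mid\fn$, and are units elsewhere. We view $b$ as a functional on $U$ by projection to $V$. By class field theory, the homomorphisms of type $\chi$ are the continuous functionals on $J$ that kill $X_1$.

Suppose that such an $h$ restricts to $b$ on $U$. By Lemma \ref{local}(a) and (c), the equation $h(\kappa_{\fn\fq})=0$ reads
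$$
b(\kappa_{\fn\fq})+\sum_{\lambda\mid\fq}v_\lambda(\kappa_{\fn\fq})\,h(\Fr_\lambda)=0.
$$
The $|\Delta|$ terms of the sum are equal, so Lemma \ref{local}(b) gives \eqref{recipeq}. In particular, an $h$ that kills $U$ must vanish, since otherwise Lemma \ref{cheb}(a) would provide a $\lambda$ making the right side of \eqref{recipeq} nonzero.

Now $U$ defines local conditions on $H^1(F,\mathcal T)=X_1/p$, where $\mathcal T=\mu_p\otimes k(\chi^{-1})$. We have just shown that the dual Selmer group is zero. Neither $\mathcal T$ nor its Cartier dual has invariants. The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} therefore gives the dimension of the Selmer group as $\sum_v(\dim U_v-\dim H^0(F_v,\mathcal T))$. The places above $p$ contribute $2$ in total, the complex place contributes $-1$, and the others contribute $0$. So the Selmer group is the line spanned by $\kappa_\fn$. As $b$ kills this line, it extends from $U$ to a functional on $J$ that kills $X_1$.
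\end{proof}

\subsection{Leading terms}\label{leading}

Let $\fm$ be $\fn$ or $\fn\fq$, and let $\Sigma$ be a finite set of primes of $F$ that split completely in $F^\fm$. For $K=L$ or $L_0$, set $V_\Sigma(K)=\bigoplus_{w\mid\Sigma}K_w^\times\otimes k$. A choice of one prime of $F^\fm$ above each prime of $\Sigma$ gives a $\Gal(K/F)$-equivariant map $\loc\colon(KF^\fm)^\times\otimes W\to V_\Sigma(K)$. Put
$$
\cL(y)=\sum_{g\in G_\fm}\loc(gy)\,g\ \in\ V_\Sigma(K)\otimes_kk[G_\fm].
$$
With $x_\fl=\tau_\fl-1$, the ring $k[G_\fm]=k[x_\fl:\fl\mid\fm]/(x_\fl^M)$ is graded by total degree. We write $O(j)$ for terms of degree at least $j$. Let $x_\fn=\prod_{\fl\mid\fn}x_\fl$, and let $r$ be its degree.

\begin{lemma}\label{lead}
There is an element $\tilde\kappa_\fn$ of the $\chi$-part of $V_\Sigma(L)$, whose norm to $V_\Sigma(L_0)$ is $\kappa_\fn$, such that
$$
\cL(u_\fn)=\kappa_\fn x_\fn+O(r+1),\qquad\cL(\tilde u_\fn)=\tilde\kappa_\fn x_\fn+O(r+1).
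$$
If $\fm=\fn\fq$, write $\sigma_\fq=(\sigma,\prod_\fl\tau_\fl^{i_\fl})\in P\times G_\fn$ and set $x_0=-\sum_\fl i_\fl x_\fl$. Then
$$
\cL(u_{\fn\fq})=(\kappa_\fn x_0+\kappa_{\fn\fq}x_\fq)\,x_\fn+O(r+2),\qquad\cL(\tilde u_{\fn\fq})=(\sigma-1)\tilde\kappa_\fn\,x_\fn+O(r+1).
$$
\end{lemma}

\begin{proof}
Since $\tau_\fl^i=(1+x_\fl)^i$, the coefficient of $\prod_{\fl\mid\fm}x_\fl$ in $\cL(y)$ is $\loc(D_\fm y)$. Setting $x_\fl=0$ in $\cL(y)$ gives $\cL(\Nm_\fl y)$, formed at level $\fm/\fl$. Each $\fl\mid\fn$ splits completely in $LF^{\fm/\fl}$, so by \eqref{ES2} all four expressions are divisible by $x_\fn$. The first two formulas follow, with $\tilde\kappa_\fn=\loc(D_\fn\tilde u_\fn)$. For the last two, setting $x_\fq=0$ gives $\cL((\sigma_\fq-1)u_\fn)$ and $\cL((\sigma_\fq-1)\tilde u_\fn)$. We evaluate these using $\cL(gy)=g^{-1}\cL(y)$ for $g\in G_\fn$.
\end{proof}

Given a bilinear form $B\colon V_\Sigma(L_0)\times V_\Sigma(L)\to k$, set
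$$
B_\fm(y,y')=\sum_{g\in G_\fm}B(\loc(gy),\loc(gy')).
$$
Let $\#$ be the involution $g\mapsto g^{-1}$ of $k[G_\fm]$. It multiplies a monomial of degree $j$ by $(-1)^j$, up to $O(j+1)$. Extending $B$ linearly over $k[G_\fm]$, we have
\begin{equation}\label{product}
B\bigl(\cL(y),\cL(y')^\#\bigr)=\sum_{g\in G_\fm}B_\fm(gy,y')\,g.
\end{equation}

\section{Generators for the tame kernel}\label{gens}

In \S\ref{reduce}, we state the generation theorem and reduce it to ruling out a certain functional on $K_2$. By Tate's sequence, that functional is either nonzero on ideal classes or a combination of Hilbert symbols. We treat the two cases in \S\ref{global} and \S\ref{hilbert}.

\subsection{Statement and first reductions}\label{reduce}

\begin{theorem}\label{generate}
Let $p\ge5$, let $\fN$ be rigid, and let $F\subset K\subset F(\fN)$. Fix $a>1$ prime to $6p\fN$ and $\fc$ prime to $p\fN$. Then $K_2(\cO_K)_p$ is generated by the elements
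$$
\Nm_{F(\fM)/K}\{u,u'\},\qquad u,u'\in C(\fM),
$$
where $\fM$ runs over the multiples of $\fN$ prime to $a\fc$.
\end{theorem}

The proof occupies the rest of this section. The given elements span a Galois submodule of the finite group $K_2(\cO_K)_p$. Suppose that it is proper. Then it is killed by a nonzero homomorphism $\varphi_K\colon K_2(\cO_K)_p\to\overline{\F}_p$ satisfying $\varphi_K(gy)=\nu(g)\varphi_K(y)$ for some character $\nu$ of $\Gal(K/F)$.

Choose a rational prime $\ell\nmid2pa\,\Nm\fc$. Let $\chi$ be a character of order $\ell^j$ of the cyclotomic $\Z_\ell$-extension of $F$, and set
$$
\chi'=\nu\chi^{-1},\qquad\fM=\fN p\,\ell^{j+1}.
$$
As $j$ grows, the order of $\chi$ tends to infinity on $\sigma_{a\cO}$, on the inertia groups above $\ell$, and on the decomposition group of each prime dividing $\fN p\ell$. For large $j$, the characters $\chi$ and $\chi'$ are thus generic and distinct. We fix such a $j$ and adopt the notation of Section \ref{deriv}.

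By Lemma \ref{normonto}, the $W$-linear functional
$$
\varphi=\varphi_K\circ\Nm_{L/K}\colon K_2(\cO_L)\otimes W\to k
$$
is nonzero, where we enlarge $k$ if necessary. It transforms by $\nu=\chi\chi'$.

\begin{lemma}\label{vanish}
Let $L'\subset F(\fM\fm)$ be a $p$-extension of $L$, with $\fm$ squarefree and prime to $a\fc\fM$. Suppose that $y$ and $y'$ lie in the $W[\Gal(L'/F)]$-modules generated by the $\chi$- and $\chi'$-components of $\Nm_{F(\fM\fm)/L'}z_\fm$. Then $\varphi(\Nm_{L'/L}\{y,y'\})=0$.
\end{lemma}

\begin{proof}
As $\chi$ is ramified, there is a $g\in\Delta$ that fixes the Hilbert class field and has $\chi(g)\ne1$. By \eqref{CM}, $(g-1)z_\fm\in C(\fM\fm)$ for any lift of $g$. Since $\chi(g)-1$ is a unit, $y$ is the norm of an element of $C(\fM\fm)\otimes W$. In particular, $y$ itself lies in that module. Similarly, $y'$ is the norm of some $y''\in C(\fM\fm)\otimes W$. The projection formula gives $\{y,y'\}=\Nm_{F(\fM\fm)/L'}\{y,y''\}$, and the transfer of this to $K$ is killed by $\varphi_K$.
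\end{proof}

Using Proposition \ref{primitive}, we fix a primitive admissible ideal $\fn$.

\subsection{Functionals that detect ideal classes}\label{global}

Suppose that $\varphi\circ\iota\ne0$, with $\iota$ as in Theorem \ref{tate}. Class field theory turns $\varphi\circ\iota$ into a nonzero unramified homomorphism $G_L\to k$. It stays nonzero on $G_{LF^\fn}$, as $G_\fn$ is generated by inertia groups. So do the Kummer characters of $\kappa_\fn$ and $\kappa_\fn'$, by Lemma \ref{cheb}(a). Choose a prime $\fq$ of $F$ that splits completely in $LF^\fn$, with a prime $\lambda_0\mid\fq$ of $L$ at whose Frobenius all three are nonzero. This $\fq$ need not be auxiliary.

Let $L'$ be the degree $p$ extension of $LF^\fn$ inside $F(\fM\fq)F^\fn$. It is ramified exactly above $\fq$. Since $L'/F$ is abelian, the roots of unity $\zeta_\lambda$ of Proposition \ref{key} are all equal to one element $\zeta\in(\cO/\fq)^\times$. For primes $\lambda\mid\fq$ of $L$ or $LF^\fn$, define $\log_\lambda$ by \eqref{log} with $p$ in place of $M$, and extend it by zero on a fixed uniformizer of $F_\fq$. Take $\Sigma=\{\fq\}$ and
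$$
B(y,y')=\sum_{\lambda\mid\fq}\varphi([\zeta,\lambda])\log_\lambda(y)\log_\lambda(y'),
$$
the sum being over primes of $L$.

Let $v$ and $v'$ be the $\chi$- and $\chi'$-components of the norm of $z_{\fn\fq}$ to $L'$. By \eqref{ES}, they have trivial norm to $LF^\fn$. Moreover $i_\mu(gv)=\log_\mu(g\tilde u_\fn)$ for all $g\in\Gal(L'/F)$ and all primes $\mu\mid\fq$ of $LF^\fn$, and similarly for $v'$. The transfer of $[\zeta,\mu]$ to $L$ is $[\zeta,\mu\cap L]$. Thus Proposition \ref{key}, extended $W$-bilinearly, and Lemma \ref{vanish} give
$$
0=\varphi(\Nm_{L'/L}\{Dgv,v'\})=\sum_{\mu\mid\fq}\varphi([\zeta,\mu\cap L])\log_\mu(g\tilde u_\fn)\log_\mu(\tilde u_\fn').
$$
Summing over $P$, we obtain $B_\fn(gu_\fn,\tilde u_\fn')=0$ for all $g\in G_\fn$.

By Lemma \ref{lead}, the coefficient of $x_\fn^2$ in \eqref{product} now yields $B(\kappa_\fn,\tilde\kappa_\fn')=0$. On the other hand, $[\zeta,g\lambda_0]=g[\zeta,\lambda_0]$ and $\nu=\chi\chi'$, so
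\begin{align*}
B(\kappa_\fn,\tilde\kappa_\fn')&=\varphi([\zeta,\lambda_0])\sum_{g\in\Delta\times P}\nu(g)\log_{\lambda_0}(g^{-1}\kappa_\fn)\log_{\lambda_0}(g^{-1}\tilde\kappa_\fn')\\
&=|\Delta|\,\varphi([\zeta,\lambda_0])\log_{\lambda_0}(\kappa_\fn)\log_{\lambda_0}(\kappa_\fn').
\end{align*}
This is nonzero by the choice of $\lambda_0$, a contradiction.

\subsection{Combinations of Hilbert symbols}\label{hilbert}

We now know that $\varphi\circ\iota=0$. Take $\Sigma$ to be the set of primes above $p$. By Theorem \ref{tate}, $\varphi$ is induced by a form
$$
B=\sum_{w\mid p}c_w(\ ,\ )_w
$$
on $V_\Sigma(L)$. The function $w\mapsto c_w\in k$ is nonconstant, and it is unique up to adding a constant. The primes above $p$ split in $F^\fm$, so $\varphi(\Nm_{LF^\fm/L}\{y,y'\})=B_\fm(y,y')$ for units $y,y'$. By Lemma \ref{vanish} and \eqref{product},
\begin{equation}\label{zero}
B\bigl(\cL(u_\fm),\cL(\tilde u_\fm')^\#\bigr)=0
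\end{equation}
whenever $\fm$ is admissible, or is the product of an admissible ideal with an auxiliary prime.

Recall that $(gy,gy')_{gw}=\omega(g)(y,y')_w$. After averaging over $\Delta$, the equivariance of $\varphi$ takes the form
\begin{equation}\label{coeffs}
c_{gw}=\nu\omega^{-1}(g)\,c_w\quad(g\in\Delta),\qquad c_{gw}=c_w+\psi(g)\quad(g\in P),
\end{equation}
for a homomorphism $\psi\colon P\to k$ that is trivial on the decomposition groups above $p$.

\subsubsection{The case $\psi\ne0$}

Since $\Delta$ and $P$ commute, \eqref{coeffs} forces $\nu=\omega$. By Lemma \ref{cheb}, there is an auxiliary $\fq$, with Frobenius $\sigma\in P$ and a prime $\lambda\mid\fq$ of $L_0$, such that $\psi(\sigma)$, $\log_\lambda\kappa_\fn$ and $\log_\lambda\kappa_\fn'$ are nonzero. Take the coefficient of $x_\fn^2x_\fq$ in \eqref{zero} for $\fm=\fn\fq$. Using Lemma \ref{lead}, then \eqref{coeffs} and the projection formula, we get
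$$
0=B(\kappa_{\fn\fq},(\sigma-1)\tilde\kappa_\fn')=\psi(\sigma)\sum_{w\mid p}(\kappa_{\fn\fq},\kappa_\fn')_w,
$$
where the last sum is over primes of $L_0$.

The Hilbert symbol of $\kappa_{\fn\fq}$ and $\kappa_\fn'$ vanishes outside $p\fq$, by Lemma \ref{local}(a) and (c). At $\lambda$, it is a nonzero multiple of $\log_\lambda(\kappa_\fn)\log_\lambda(\kappa_\fn')$, by Lemma \ref{local}(b). It has the same value at all $|\Delta|$ primes above $\fq$, since $\chi\chi'=\omega$. This contradicts Hilbert reciprocity.

\subsubsection{The case $\psi=0$}

Here $c_w$ depends only on the prime of $L_0$ below $w$. Let $B_0$ be the corresponding combination of Hilbert symbols of $L_0$. By the projection formula, \eqref{zero} becomes $B_0(\cL(u_\fm),\cL(u_\fm')^\#)=0$. For any admissible $\fn$, the coefficient of $x_\fn^2$ gives
\begin{equation}\label{first}
B_0(\kappa_\fn,\kappa_\fn')=0.
\end{equation}
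If $\fq$ is auxiliary for $\fn$ and $\sigma_\fq$ generates $G_\fl$ for some $\fl\mid\fn$, then $x_\fl$ occurs in $x_0$. The monomial $x_\fn^2x_\fl x_\fq$ is nonzero as $M\ge5$, and its coefficient gives
\begin{equation}\label{second}
B_0(\kappa_{\fn\fq},\kappa_\fn')+B_0(\kappa_\fn,\kappa_{\fn\fq}')=0.
\end{equation}

If $\nu=\omega$, then $c_w$ depends only on the prime of $F$ below $w$. Since $c_w$ is nonconstant, $p$ then splits in $F$, and we subtract a constant so that $c_w$ vanishes above one of its two factors. In all cases, fix a prime $\fp$ of $F$ above which the $c_w$ are nonzero. The form $B_0$ is nondegenerate above $\fp$ and transforms by $\chi\chi'$, so it pairs $V_\fp$ and $V_\fp'$ perfectly.

We may suppose that $\kappa_\fn'$ has nonzero image in $V_\fp'$. Indeed, if it does not, apply Proposition \ref{recip} for $\chi'$ to a nonzero functional on $V_\fp'$, obtaining a nonzero homomorphism $h_1$. Choose $\fq$ split completely in $\Omega_\fn^+$ with $h_1(\Fr_\lambda)$, $\log_\lambda\kappa_\fn$ and $\log_\lambda\kappa_\fn'$ nonzero. Then $\fn\fq$ is primitive by Lemma \ref{local}(b), and $\kappa_{\fn\fq}'$ is nonzero in $V_\fp'$ by \eqref{recipeq}. We replace $\fn$ by $\fn\fq$.

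By \eqref{first}, Proposition \ref{recip} applies to $b=B_0(\,\cdot\,,\kappa_\fn')$ and $b'=B_0(\kappa_\fn,\,\cdot\,)$. It yields $h\ne0$ of type $\chi$ and $h'$ of type $\chi'$. If $\nu=\omega$, then $V_\fp$ is a line, so \eqref{first} shows that $\kappa_\fn$ vanishes in $V_\fp$. Hence
\begin{equation}\label{hprime}
h'=0\quad\text{if }\nu=\omega.
\end{equation}

Let $f$ and $f'$ be the Kummer characters of $\kappa_\fn$ and $\kappa_\fn'$, and consider the function $Q=hf+h'f'$ on $G_{L_0}$. Fix $\fl\mid\fn$. By Lemma \ref{cheb}(b), some $s_0\in G_{\Omega_\fn}$ maps to a generator of $G_\fl$. Equations \eqref{recipeq} and \eqref{second}, together with the Chebotarev theorem, show that $Q$ vanishes on the coset $s_0G_{\Omega_\fn^+}$. For $s\in G_{\Omega_\fn^+}$, we deduce
$$
2Q(s)=Q(s_0s)+Q(s_0s^{-1})-2Q(s_0)=0.
$$

The restrictions of $h,f,h',f'$ to $G_{\Omega_\fn^+}$ are $k$-valued linear forms on a finite-dimensional $\F_p$-vector space. As $p$ is odd, the relation $hf=-h'f'$ holds as an identity of polynomials. Its left side is nonzero by Lemma \ref{cheb}(a). So $h'\ne0$, and by unique factorization $f$ is proportional to $f'$ or to $h'$. Comparing types, we find that $\chi=\chi'$ or $\chi\chi'=\omega$. The first is excluded by the choice of $\chi$, and the second by \eqref{hprime}. This contradiction completes the proof of Theorem \ref{generate}. \qed

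\section{The image of the Eisenstein map}\label{image}

Let $p\ge7$, and let $\fN$ be rigid. We prove the main theorem and two consequences in \S\ref{main}. In \S\ref{euc}, we obtain an explicit formula and explicit generators over Euclidean fields.

\subsection{Surjectivity}\label{main}

\begin{theorem}\label{surj}
Set $Y=K_2(\cO_{F(\fN)})_p$.
\begin{enumerate}
\item[a.] For each $\fc$ prime to $6p\fN$, the image of $\cPi_\fN$ contains $(\Nm\fc^2-\sigma_\fc)Y$.
\item[b.] The image of $\Pi_\fN$ contains $\varepsilon Y$.
\item[c.] If $\fN$ is not a prime power, then $\Pi_\fN$ induces a surjection from $H_1(Y_1(\fN),\zp)/I\,H_1(Y_1(\fN),\zp)$ onto $\varepsilon Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) follows from Corollary \ref{inimage} and Theorem \ref{generate}. The image of $\Pi_\fN$ is Galois stable by Proposition \ref{hecke}. By \eqref{unsmooth} and (a), it therefore contains $\varepsilon(\Nm\fc^2-\sigma_\fc)Y$ for every $\fc$, and these groups span $\varepsilon Y$. This proves (b). Proposition \ref{hecke} also shows that $\Pi_\fN$ factors through the quotient by $I$. Finally, if $\fN$ is not a prime power, then each $\cPi_\fN$ takes values in $Y$, by the main theorem of \cite[\S1.1]{LSSW}.
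\end{proof}

Only part (c) depends on results of \cite{LSSW}. Part (b) already forces Eisenstein classes to exist at the expected level.

\begin{corollary}
If a character $\nu\ne\omega^2$ of $\Gal(F(\fN)/F)$ occurs in $K_2(\cO_{F(\fN)})\otimes\overline{\F}_p$, then $H^1(Y_1(\fN),\overline{\F}_p)$ contains a nonzero class on which $T_\fl$ acts by $\Nm\fl+\nu(\sigma_\fl)$ for all $\fl\nmid\fN$.
\end{corollary}

\begin{proof}
The character $\nu$ occurs in the image of $\Pi_\fN$, so that image has a nonzero functional transforming by $\nu$. Compose it with $\Pi_\fN$.
\end{proof}

Next, set $F_r=F(\fN p^r)$ for $r\ge1$. The two-variable Iwasawa module
$$
X=\varprojlim_r\Cl(\cO_{F_r}[\tfrac1p])\otimes\zp
$$
has its twist $X(1)$ embedded in $\varprojlim_rK_2(\cO_{F_r})_p$, by the version of Theorem \ref{tate} modulo $p^r$ \cite[\S3]{Ke}. We form the inverse limit of homology groups using the maps of Proposition \ref{level}.

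\begin{corollary}
The image of $\varprojlim_r\Pi_{\fN p^r}$ on $\varprojlim_rH_1(Y_1(\fN p^r),\zp)$ contains $\varepsilon\varprojlim_rK_2(\cO_{F_r})_p$, and in particular it contains $\varepsilon(X(1))$.
\end{corollary}

\begin{proof}
The maps $\Pi_{\fN p^r}$ are compatible by Proposition \ref{level} and \eqref{unsmooth}. By Theorem \ref{surj}(b), the preimages of the terms of a compatible sequence form an inverse system of nonempty compact sets.
\end{proof}

\subsection{Euclidean fields}\label{euc}

Suppose that $\cO$ is Euclidean and $p\nmid30\,\Nm\fN$, so that $\varepsilon=1$. Choose $a>1$ with $a\equiv1\bmod6\,\Nm\fN$ and $a\equiv2\bmod p$. For nonzero $s\in E[\fN]$, define the elliptic $\fN$-unit
$$
\theta_s={}_a\theta(s)\otimes(a^2-1)^{-1}\in\cO_{F(\fN)}[1/\fN]^\times\otimes\zp.
$$
We take $A=E^2$, with $\GL_2(\cO)$ acting on columns.

\begin{lemma}\label{unip}
We have $\Pi_\fN[x,\gamma]=0$ whenever $\gamma\in\Gamma_x$ is unipotent.
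\end{lemma}

\begin{proof}
Choose a prime element $\pi$ with $\pi\equiv1\bmod\fN$ and $\pi\equiv2\bmod p$. After conjugating the pair $(x,\gamma)$ and taking a prime-to-$p$ power of $\gamma$, we may suppose that $\gamma=n(\alpha)$ with $\alpha\in\pi\bar\pi\fN$. The isogenies defining $T_\pi$ can be taken to be $\smat{\pi&0\\0&1}$ and $\smat{1&j\\0&\pi}$, with $j\in\fN$ running over the classes modulo $\pi$. They fix $x$, and they conjugate $\gamma$ to $n(\pi\alpha)$ and $n(\alpha/\pi)$, respectively. So $T_\pi[x,\gamma]=(\pi+\bar\pi)[x,\gamma]$. By Proposition \ref{hecke}, $\Pi_\fN[x,\gamma]$ is killed by $(\pi-1)(\bar\pi-1)$, which is prime to $p$.
\end{proof}

\begin{theorem}\label{euclid}
The image of $\Pi_\fN$, and hence $K_2(\cO_{F(\fN)})_p$, is contained in the $\zp$-span of the symbols $\{\theta_s,\theta_{s'}\}$ with $s,s'\in E[\fN]$ nonzero.
\end{theorem}

\begin{proof}
Take $x=(t,t)$ with $t$ of level $\fN$. The homology is generated by the classes $[x,\gamma]$ with $\det\gamma=1$, and such a $\gamma$ is a product $g_r\cdots g_1$ of elementary matrices. We may delete a factor $g_m$ that fixes $x_{m-1}$, or alter the entry of a factor by an element of $\fN$. Either operation multiplies $\gamma$ by a unipotent element of $\Gamma_x$, so it does not change $\Pi_\fN[x,\gamma]$, by Lemma \ref{unip}.

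By deleting and merging factors, we arrange that upper and lower factors alternate and that no $g_m$ fixes $x_{m-1}$. No $x_m$ then has a zero coordinate, since such a point would be fixed by $g_m$ or by $g_{m+1}$. So $\gamma$ is a loop, and we may make its entries divisible by $a$.

As $a\equiv1\bmod\fN$, each $d_{ij}$ fixes $x$, and conjugation by $d_{ij}$ does not change the entries modulo $\fN$. The left side in Proposition \ref{loop} is thus $(a^2-1)^2\,\cPi_\fN[x,\gamma]$. Writing $x_m=(s_m,s_m')$ and letting $\fc$ vary, we obtain from \eqref{unsmooth} the formula
$$
\Pi_\fN[x,\gamma]=\sum_{g_m\ \mathrm{lower}}\bigl(\{\theta_{s_{m-1}},\theta_{s_{m-1}'}\}-\{\theta_{s_m},\theta_{s_m'}\}\bigr).
$$
The assertion on the tame kernel now follows from Theorem \ref{surj}(b).
\end{proof}

\end{document}
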